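# The cohomology of moduli spaces of pointed curves has no gaps above degree 2g

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $g\ge3$ and $n\ge12g$, we show that $H^k(\mathcal M_{g,n};\mathbb Q)\neq0$ in every degree $k$ from $2g+1$ up to the virtual cohomological dimension. The main new ingredient is a family of secondary characteristic classes, one in each degree above $2g$, built from Abel–Jacobi maps. They are nonzero already on the configuration space of a single curve.

## 1. Introduction

For which $k$, $g$ and $n$ is $H^k(\mathcal M_{g,n})$ nonzero? In the stable range, the answer follows from the theorem of Madsen and Weiss [MW]. Harer showed that the cohomology vanishes above degree $4g-4+n$ when $n\geq1$ [Har]. Between these two ranges, Euler characteristics show that there is a great deal of cohomology [HZ], but they do not say in which degrees it lies.

This question motivates the work of Payne and Willwacher on weight two Euler characteristics [PW2]. It also motivates the constructions of classes in individual weights in [CGP1, CGP2, PW1, PW3]. Here we answer it in all degrees $k>2g$, once the number of marked points exceeds a fixed multiple of the genus.

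### 1.1. Statement of main result

**Theorem 1.1.** *Let $g\ge3$, $n\ge12g$ and $k>2g$. Then*
$$H^k(\mathcal M_{g,n})\ne0\quad\Longleftrightarrow\quad k\le 4g-4+n .$$

The proof combines three constructions, which cover overlapping intervals of degrees.

**Theorem 1.2.** *Let $g\ge3$.*

1. *For each $k>2g$ and $n\ge4(k-g)$, there is a class in $H^k(\mathcal M_{g,n})$ whose restriction to the configuration space $\mathrm{Conf}_n(C)$ of a fixed curve $C$ is nonzero.*
2. *For $n\ge g+3$, the middle cohomology $H^{3g-3+n}(\mathcal M_{g,n})$ is nonzero.*
3. *For $n\ge10g+5$, the top cohomology $H^{4g-4+n}(\mathcal M_{g,n})$ is nonzero.*

The class $\psi_1^{g-1}$ is nonzero on $\mathcal M_{g,1}$ [Fa], so every even degree $k\le 2g-2$ also occurs, by Lemma 2.1. For $n\ge 12g$ this leaves undecided only the degree $2g$ and the odd degrees between the stable range and $2g$.

The results fall short of the original question in one important respect: they require many marked points, and say nothing about $\mathcal M_g$ itself. See §6.

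### 1.2. Relations to earlier work

Part (1) produces classes of both parities in degrees where tautological classes vanish [Lo] and below the degrees reached by top weight cohomology. Its source is the identity $\Lambda^{2g+1}H^1(C)=0$. On the universal Jacobian, this identity gives the relation $\theta^{g+1}=0$ used by Hain [Hai] to obtain tautological relations. We use its syzygies instead. These are the linear syzygies of Pfaffian ideals, which go back to Józefiak, Pragacz and Weyman [JPW]. Nonvanishing is checked in the model of Kriz and Totaro for configuration spaces [Kr, To].

Parts (2) and (3) use established methods, and are needed here with bounds linear in $g$. Part (2) combines the tropical description of weight zero cohomology [CGP2] with ribbon graphs. Part (3) decorates graphs with elliptic cusp forms, as in [PW3]. The cocycle used there is modeled on the Lie words in Kontsevich's graph operad [Ko].

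## 2. Preliminaries

### 2.1. Notation and conventions

Moduli spaces are complex orbifolds. Cohomology has rational coefficients, which we extend to $\mathbb R$ or $\mathbb C$ when using differential forms. Throughout, $g\ge3$. Poincaré duality identifies $H_c^j(\mathcal M_{g,n})$ with the dual of $H^{6g-6+2n-j}(\mathcal M_{g,n})$.

We use Harer's theorem in the following form [Har]. For $n\ge1$, the cohomology of $\mathcal M_{g,n}$ with coefficients in any local system of $\mathbb Q$-vector spaces vanishes above degree $4g-4+n$.

### 2.2. Adding a marked point

Let $\pi\colon\mathcal M_{g,n+1}\to\mathcal M_{g,n}$ be the forgetful map.

**Lemma 2.1.** *The pullback $\pi^*$ is injective on cohomology.*

*Proof.* Let $\mathcal C\to\mathcal M_{g,n}$ be the universal curve and $D$ the union of the marked sections, so that $\mathcal M_{g,n+1}=\mathcal C\smallsetminus D$. The line bundle $\omega_{\mathcal C/\mathcal M}(D)$ is trivial along $D$, so its Chern class lifts to $u\in H^2(\mathcal C,D)$. Multiplying by $u$ and integrating along the fibers gives a map $H^\bullet(\mathcal C\smallsetminus D)\to H^\bullet(\mathcal M_{g,n})$. It sends $\pi^*x$ to $(2g-2+n)x$. ∎

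**Lemma 2.2.** *If $n\ge2$ and $H^{4g-4+n}(\mathcal M_{g,n})\ne0$, then $H^{4g-3+n}(\mathcal M_{g,n+1})\ne0$.*

*Proof.* By Harer's theorem and the Leray spectral sequence,
$$H^{4g-3+n}(\mathcal M_{g,n+1})\cong H^{4g-4+n}(\mathcal M_{g,n};R^1\pi_*\mathbb Q).$$
Taking residues at the punctures gives a surjection from $R^1\pi_*\mathbb Q$ onto the constant local system $\mathbb Q^{n-1}$. The functor $H^{4g-4+n}(\mathcal M_{g,n};-)$ is right exact, again by Harer's theorem. ∎

### 2.3. A model for configuration spaces

Let $C$ be a smooth projective curve of genus $g$. Let $E$ be the graded commutative algebra generated over $H^\bullet(C^n)$ by elements $G_{ij}=G_{ji}$ of degree one, for $i\ne j$, subject to
$$(\mathrm{pr}_i^*u-\mathrm{pr}_j^*u)\,G_{ij}=0,\qquad G_{ij}G_{jl}+G_{jl}G_{li}+G_{li}G_{ij}=0 .$$
Here $u\in H^\bullet(C)$ and $i,j,l$ are distinct. The differential sends $G_{ij}$ to the diagonal class $\Delta_{ij}$.

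The dg algebra $E$ is quasi-isomorphic to the algebra of differential forms on $\mathrm{Conf}_n(C)$, compatibly with the maps from $H^\bullet(C^n)$ on cohomology [Kr, To]. It has a *weight grading*, preserved by the differential, in which $H^j(C^n)$ has weight $j$ and $G_{ij}$ has weight two.

### 2.4. The Getzler–Kapranov complex

For a stable graph $\Gamma$, write $\overline{\mathcal M}_\Gamma=\prod_v\overline{\mathcal M}_{g_v,n_v}$. By Deligne's weight spectral sequence, the part of Hodge type $(p,0)$ in $\mathrm{gr}^W_pH_c^{p+e}(\mathcal M_{g,n})$ is the $e$th cohomology of the complex with terms
$$\bigoplus_{|E(\Gamma)|=e}\big(H^{p,0}(\overline{\mathcal M}_\Gamma)\otimes\det E(\Gamma)\big)_{\mathrm{Aut}(\Gamma)};\tag{2.1}$$
see [GK, PW1]. The differential is the sum of the pullbacks to the boundary divisors of each factor $\overline{\mathcal M}_{g_v,n_v}$. The new edge is placed first in the orientation.

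## 3. Secondary classes from Abel–Jacobi maps

In this section we prove Theorem 1.2(1). Fix $e\ge1$ and put $N=2g+2e$. We construct a class of degree $2g+e$ on $\mathcal M_{g,2N}$.

### 3.1. A Koszul complex

Let $H=H^1(C;\mathbb R)$, with symplectic basis $\alpha_1,\beta_1,\dots,\alpha_g,\beta_g$. Let $A$ be the exterior algebra on the following generators of degree one:

- a copy $\{v_a: v\in H\}$ of $H$, for each $a\in\{1,\dots,N\}$;
- an element $\eta_{ab}=\eta_{ba}$, for each pair $a\ne b$.

Define a differential by $dv_a=0$ and
$$d\eta_{ab}=\omega_{ab}:=\sum_{i=1}^g\big((\alpha_i)_a(\beta_i)_b-(\beta_i)_a(\alpha_i)_b\big).$$
Note that $\omega_{ab}=\omega_{ba}$.

The group $\mathrm{Sp}(H)$ acts on $A$. There is also a $\mathbb Z^N$-grading, which counts the occurrences of each index and is preserved by $d$. We call the part of multidegree $(1,\dots,1)$ *multilinear*.

Let $F=\mathbb R[w_{ab}]\otimes\Lambda(\eta_{ab})$, where $w_{ab}=w_{ba}$ has degree two and $d\eta_{ab}=w_{ab}$. Sending $w_{ab}$ to $\omega_{ab}$ defines a map of dg algebras $F\to A^{\mathrm{Sp}(H)}$.

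Consider this map on multilinear elements containing exactly $i$ factors $\eta$. The fundamental theorems of invariant theory [GW] say that perfect matchings of $m$ points span $(H^{\otimes m})^{\mathrm{Sp}(H)}$, and that they are linearly independent for $m\le2g$. Hence:

$$\text{the map is surjective for all } i,\text{ and injective if } N-2i\le 2g.\tag{3.1}$$

Put $r=2g+e+1$, so that $N=r+e-1$. Define a multilinear element of $F$ by
$$\tilde z=\sum_{\sigma\in\mathbb S_r}w_{\sigma(1)\sigma(2)}\cdots w_{\sigma(2g-1)\sigma(2g)}\;\eta_{\sigma(2g+1)\sigma(2g+2)}\prod_{i=1}^{e-1}\eta_{\sigma(2g+2+i),\,r+i}.$$
Let $z\in A^{\mathrm{Sp}(H)}$ be its image. It has degree $2g+e$.

**Proposition 3.1.** *The element $z$ is closed, and is not exact in $A$.*

*Proof.* Each term of $dz$ contains at least $2g+1$ generators $v_{\sigma(j)}$ whose indices are symmetrized. These generators anticommute, so symmetrizing their indices antisymmetrizes the corresponding vectors of $H$. Since $\Lambda^{2g+1}H=0$, we get $dz=0$.

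On the other hand, $d\tilde z\ne0$ in $F$. To see this, consider the monomial
$$w_{12}w_{34}\cdots w_{2g+1,2g+2}\prod_{i=1}^{e-1}\eta_{2g+2+i,\,r+i}.$$
It arises only by differentiating the first factor $\eta$, and its coefficient in $d\tilde z$ is $2^{g+1}(g+1)!$.

Suppose that $z=dy$. Since $\mathrm{Sp}(H)$ is reductive, we may take $y$ to be invariant and multilinear, with $e+1$ factors $\eta$. By (3.1), it has a lift $\tilde y\in F$. The element $d\tilde y-\tilde z$ has $e$ factors $\eta$ and maps to zero. As $N-2e=2g$, (3.1) gives $d\tilde y=\tilde z$. Then $d\tilde z=0$, a contradiction. ∎

### 3.2. Differential forms on the moduli space

Denote the marked points on $\mathcal M_{g,2N}$ by $p_1,q_1,\dots,p_N,q_N$. The divisor $p_a-q_a$ defines a section $x_a$ of the universal Jacobian, which is a flat bundle of real tori with fiber $H_1(C;\mathbb R)/H_1(C;\mathbb Z)$. The covariant derivative of $x_a$ is a closed one-form with values in the local system $H_1(C;\mathbb R)$.

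Pairing this form with a local flat section $v$ of $H^1(C;\mathbb R)$ gives a local closed one-form, which we assign to $v_a$. Every $\mathrm{Sp}(H)$-invariant expression in the $v_a$ then defines a global closed form. In particular this applies to $\omega_{ab}$.

Up to sign, $\omega_{ab}$ represents the first Chern class of the pullback of the rigidified Poincaré bundle along $(x_a,x_b)$; see [Hai]. That pullback is, up to duality, the Deligne pairing of $\mathcal O(p_a-q_a)$ and $\mathcal O(p_b-q_b)$. It is trivial for $a\ne b$, because the two divisors are disjoint. Hence $\omega_{ab}$ is exact.

Choose a global primitive of each $\omega_{ab}$ and assign it to $\eta_{ab}$. We obtain a map of dg algebras from $A^{\mathrm{Sp}(H)}$ to the de Rham complex of $\mathcal M_{g,2N}$. Let
$$\gamma_e\in H^{2g+e}(\mathcal M_{g,2N};\mathbb R)$$
be the class of the image of $z$.

### 3.3. Restriction to a fiber

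**Proposition 3.2.** *The pullback of $\gamma_e$ to $\mathrm{Conf}_{2N}(C)$ is nonzero.*

*Proof.* Over $\mathrm{Conf}_{2N}(C)$ the local system $H^1(C)$ is trivial. So the construction of §3.2 defines a map from all of $A$ to the de Rham complex, under which $v_a$ represents $p_a^*v-q_a^*v$. Since $A$ is a Sullivan algebra, there is a map of dg algebras $\varphi\colon A\to E$ to the model of §2.3 that induces the same map on cohomology. We must show that $\varphi(z)$ is not exact.

The classes $\Delta_{ij}$ are linearly independent. Thus the closed elements of degree one in $E$ are exactly those of $H^1(C^{2N})$, and none of them is exact except zero. It follows that $\varphi(v_a)=p_a^*v-q_a^*v$.

The class of the diagonal in $C\times C$ is
$$[\mathrm{pt}]\times1+1\times[\mathrm{pt}]-\sum_i(\alpha_i\times\beta_i-\beta_i\times\alpha_i).$$
Therefore $\varphi(\omega_{ab})=dG'_{ab}$, where
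$$G'_{ab}=-G_{p_ap_b}+G_{p_aq_b}+G_{q_ap_b}-G_{q_aq_b}.$$
Consequently $\varphi(\eta_{ab})-G'_{ab}$ lies in $H^1(C^{2N})$.

Let $\varphi_0\colon A\to E$ be the dg algebra map that agrees with $\varphi$ on the $v_a$ and sends $\eta_{ab}$ to $G'_{ab}$. Then $\varphi_0(z)$ has weight $N$, and $\varphi(z)-\varphi_0(z)$ is a sum of terms of lower weight. It therefore suffices to show that $\varphi_0(z)$ is not exact.

Let $B$ be the quotient of $A$ by the ideal generated by all products of two generators that share an index. This is a differential ideal, and $A\to B$ is an isomorphism on multilinear parts. By Proposition 3.1, $z$ is not exact in $B$.

Define $\rho\colon E\to B$ by
$$\rho(p_a^*v)=v_a\quad(v\in H),\qquad \rho(G_{p_ap_b})=-\eta_{ab}.$$
All other generators of positive degree are sent to zero. These are the point classes, the classes $q_a^*v$, and the $G_{ij}$ involving some $q_a$.

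The relations of $E$ are respected, because products of generators sharing an index vanish in $B$. The formula for the diagonal shows that $\rho$ commutes with $d$. Finally, $\rho\circ\varphi_0$ is the quotient map $A\to B$. Hence $\varphi_0(z)$ is not exact. ∎

*Proof of Theorem 1.2(1).* Take $e=k-2g$, so that $2N=4(k-g)$. Proposition 3.2 gives the result for $n=2N$ with real coefficients, and hence with rational coefficients. For larger $n$, pull back along the forgetful maps. The proof of Lemma 2.1 applies equally over $\mathrm{Conf}_n(C)$, so the restriction to the fiber remains nonzero. ∎

## 4. Planar graphs and the middle degree

Let $\Delta_{g,n}$ be the moduli space of stable tropical curves of volume one. We use two results of Chan, Galatius and Payne [CGP2]:

- $W_0H_c^j(\mathcal M_{g,n})\cong\widetilde H^{j-1}(\Delta_{g,n})$;
- the closure $\Delta^{\mathrm{br}}_{g,n}$ of the locus of tropical curves with a bridge is contractible.

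Let $Y$ be the space of tropical curves of positive volume whose rescaling lies outside $\Delta^{\mathrm{br}}_{g,n}$. Then
$$W_0H_c^j(\mathcal M_{g,n})\cong H_c^j(Y).$$
A point of $Y$ is a bridgeless metric graph with first Betti number $g$, no vertex weights, and $n$ distinct marked points.

*Proof of Theorem 1.2(2).* By Strebel's theorem [ACG], the space of metric ribbon graphs of genus zero, with faces labeled $0,\dots,g$, is homeomorphic to $\mathcal M_{0,g+1}\times\mathbb R_{>0}^{g+1}$. This is an oriented manifold of dimension $3g-3$. The boundary of each face forms an oriented circle bundle over it.

For $1\le j\le g$, choose a point labeled $j$ on the boundary of face $j$. Choose points labeled $g+1,\dots,n$ on the boundary of face $0$. Let $U$ be the open set of such data for which:

- the underlying marked metric graph lies in $Y$;
- the points $g+1,g+2,g+3$ are in positive cyclic order.

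Then $U$ is an oriented manifold of dimension $3g-3+n$.

The forgetful map $f\colon U\to Y$ is proper. Indeed, a graph has finitely many ribbon structures, and a marked point has finitely many lifts to the boundaries of the faces. A limit in $Y$ contracts only a forest and keeps the marked points distinct, so it preserves the faces and the cyclic order.

We now exhibit a point in an open top cell of $Y$ with exactly one preimage. Take a 3-connected trivalent planar graph with $g+1$ faces; such graphs exist for all $g\ge3$. Choose a spanning tree of the dual graph, rooted at face $0$. Place the markings as follows:

- Put point $j\le g$ on the edge separating face $j$ from its parent in the tree.
- Put the remaining points on the boundary of face $0$, with $g+1,g+2,g+3$ on three different edges and in positive cyclic order.

Take all markings to be distinct interior points of edges, and all lengths generic. The resulting tropical curve is trivalent and bridgeless, and has no automorphisms.

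By Whitney's theorem, the graph has exactly two planar ribbon structures, which are mirror images. Two distinct faces share at most one edge. So the points $g+1,g+2,g+3$ determine face $0$, and their cyclic order determines the ribbon structure.

The points $1,\dots,g$ must lie on distinct faces other than $0$. Working outward from the root of the spanning tree, each of them is forced onto the face for which it was chosen.

So there is exactly one preimage, and $f$ is a homeomorphism near it. A compactly supported generator near this point of $Y$ therefore pulls back to a class of integral $\pm1$ on $U$. Hence $H_c^{3g-3+n}(Y)\ne0$, and Poincaré duality on $\mathcal M_{g,n}$ gives the result. ∎

## 5. Trees of elliptic curves and the top degree

By Lemma 2.2, it suffices to prove Theorem 1.2(3) for $n=10g+5$. We construct a nontrivial cocycle in the complex (2.1).

### 5.1. Holomorphic forms in genus two

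**Lemma 5.1.** *A holomorphic form of positive degree on $\overline{\mathcal M}_{2,m}$ pulls back to zero on every boundary divisor $\overline{\mathcal M}_{1,a}\times\overline{\mathcal M}_{1,b}$.*

*Proof.* Let $\mathcal C^m$ be the $m$th fiber power of the universal curve over $\mathcal M_2$. It is birational to $\overline{\mathcal M}_{2,m}$, so holomorphic $p$-forms on the latter are the classes of type $(p,0)$ in $W_pH^p(\mathcal C^m)$.

Let $\mathbb V$ be the local system of first cohomology groups. The Leray spectral sequence degenerates, and nontrivial Tate twists do not contribute to type $(p,0)$. So only the groups
$$H^i(\mathcal M_2;\mathbb V^{\otimes S}),\qquad S\subset\{1,\dots,m\},\quad i+|S|=p,$$
can contribute. Since $\mathcal M_2$ is affine, we have $i\le3$.

The lowest weight part of such a group is a quotient of the lowest weight part of the corresponding group on $\mathcal A_2$. Petersen's computation of the cohomology of local systems on $\mathcal A_2$ shows that the latter is of Tate type for $i\le2$ [Pe, Theorem 2.1]. For $p>0$, therefore, only $i=3$ contributes.

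Hence every holomorphic form of positive degree is a sum of pullbacks of forms of top degree on the spaces $\overline{\mathcal M}_{2,S}$. The divisor in the statement maps into the boundary of $\overline{\mathcal M}_{2,S}$, where such forms vanish. ∎

### 5.2. The cocycle

Put $k_1=14$ and $k_2=\dots=k_g=10$, so that $n=1+\sum_i k_i$. Choose a nonzero cusp form $f_i$ of weight $k_i+2$ for $\mathrm{SL}_2(\mathbb Z)$.

For special points $x_0,\dots,x_{k_i}$ on a pointed elliptic curve, not necessarily distinct, set
$$\alpha_i(x_0;x_1,\dots,x_{k_i})=f_i(\tau)\,d\tau\wedge d(x_1-x_0)\wedge\dots\wedge d(x_{k_i}-x_0).$$
This form is zero if two of the points coincide. Otherwise it is the pullback of the nonzero holomorphic form on $\overline{\mathcal M}_{1,k_i+1}$ attached to $f_i$ by Eichler–Shimura theory [Ge].

Let $T$ be a stable $n$-marked tree with $g$ vertices of genus one, labeled $1,\dots,g$, and with any other vertices of genus zero. For a marking $a$, let $r_i(a)$ be the half-edge or leg at vertex $i$ that points toward $a$.

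Divide $\{1,\dots,n-1\}$ into consecutive blocks $I_1,\dots,I_g$ of sizes $k_1,\dots,k_g$, and define
$$\Omega_T=\sum_{\sigma\in\mathbb S_{n-1}}\operatorname{sgn}(\sigma)\ \bigwedge_{i=1}^g\alpha_i\Big(r_i(n);\ \big(r_i(\sigma(a))\big)_{a\in I_i}\Big).$$
This is a holomorphic form on $\overline{\mathcal M}_T$. It has degree $k_i+1$ at vertex $i$, and total degree $p=n-1+g$. It has three properties.

(a) If $T'$ is obtained from $T$ by splitting off a vertex of genus zero, then $\Omega_T$ pulls back to $\Omega_{T'}$.

(b) It pulls back to zero when a genus one vertex is replaced by a genus zero vertex with a loop. This is because moduli spaces in genus zero have no holomorphic forms of positive degree.

(c) If two markings $a,b$ lie on the same vertex of genus zero, then $\Omega_T=0$. Indeed, $r_i(a)=r_i(b)$ for all $i$. If $a,b<n$, the terms cancel in pairs under the transposition $(ab)$. If $b=n$, every term is zero.

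Call a tree on the vertices $1,\dots,g$ *increasing* if, when it is rooted at $1$, each vertex has a larger label than its parent. Write $\epsilon_i$ for the edge from $i$ to its parent. In (2.1), put
$$c=\sum_T\Omega_T\otimes\epsilon_2\wedge\dots\wedge\epsilon_g .$$
The sum runs over all increasing trees with $g$ vertices of genus one, and over all distributions of the markings. The vertex labels are forgotten after each term is formed.

**Proposition 5.2.** *The cochain $c$ is a cocycle and is not a coboundary.*

*Proof.* By (a) and (b), the differential of $c$ is a combination of the forms $\Omega_{T'}$, where $T'$ is a labeled tree with one vertex $v$ of genus zero. If $v$ has only one edge, it carries at least two markings, and $\Omega_{T'}=0$ by (c).

Otherwise, root $T'$ at vertex $1$. Let $u$ be the parent of $v$, and let $u_1<\dots<u_s$ be its children. The tree $T'$ arises from an increasing tree by splitting a vertex exactly when contracting an edge at $v$ gives an increasing tree.

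Contracting $vu_j$ with $j\ge2$ makes $u_1$ a child of $u_j$, so the result is not increasing. Contracting $uv$ gives an increasing tree if and only if contracting $vu_1$ does. In that case the two induced orientations of $T'$ differ by exchanging the edges $uv$ and $vu_1$. The two terms therefore cancel, and $c$ is a cocycle.

Now let $P$ be the path $1-2-\dots-g$, with the markings $I_i$ on vertex $i$ and the marking $n$ on vertex $1$. We compute $\Omega_P$. At vertex $g$, all markings outside $I_g$ point toward the same node as $n$. So a nonzero term must have $\sigma(I_g)=I_g$. Descending along the path, we find $\sigma(I_i)=I_i$ for every $i$. All such terms are equal and nonzero, so $\Omega_P\ne0$.

The marked path underlying $P$ has no automorphisms. Consider the component of $c$ on this path that has degree $15$ at the vertex carrying $n$ and degree $11$ at every other vertex. Only one increasing labeling contributes to it, so it equals $\Omega_P\neq0$.

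The same component of any coboundary is a sum of pullbacks from graphs obtained by contracting an edge of $P$. Each of these graphs has a vertex of genus two. By Lemma 5.1, the pullbacks have no component of positive degree at every vertex of $P$. Hence $c$ is not a coboundary. ∎

*Proof of Theorem 1.2(3).* The cocycle $c$ has $g-1$ edges and weight $p=n-1+g$. It therefore gives a nonzero class in $H_c^{2g-2+n}(\mathcal M_{g,n})$ for $n=10g+5$. This group is dual to $H^{4g-4+n}(\mathcal M_{g,n})$. Lemma 2.2 gives all larger $n$. ∎

## 6. Proof of Theorem 1.1 and discussion

*Proof of Theorem 1.1.* Vanishing above degree $4g-4+n$ is Harer's theorem. For the other direction, apply Theorem 1.2 with $m\le n$ marked points, and pull back using Lemma 2.1. We find that $H^k(\mathcal M_{g,n})\ne0$ for $k$ in each of the intervals
$$\left[\,2g+1,\ g+\tfrac n4\,\right],\qquad [\,4g,\ 3g-3+n\,],\qquad[\,14g+1,\ 4g-4+n\,].$$
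For $g\ge3$ and $n\ge12g$, we have $g+n/4\ge4g$ and $3g-3+n\ge14g$. So the intervals cover every integer from $2g+1$ to $4g-4+n$. ∎

The constant $12$ comes from using a separate pair of marked points for each Abel–Jacobi section, and we have not tried to optimize it. A linear bound on $n$ is, however, unavoidable for this method. The group $H^k(\mathrm{Conf}_n(C))$ vanishes for $k>n+1$, so a class of degree above $2g$ can be detected on a fiber only when $n\ge2g$. For bounded $n$, and in particular for $\mathcal M_g$, the arguments here do not decide which degrees between $2g$ and $3g-3$ carry cohomology.
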